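# Scalar-Flat Kähler Metrics on Affine Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the rescaled limits of a continuity path for scalar-flat Kähler metrics on an asymptotically conical affine manifold of dimension at least three, and we rule them out whenever the asymptotic cone is scalar-flat. As a consequence, the complement of a smooth ample divisor $D$ carries a complete scalar-flat Kähler metric as soon as $c_1(N_D)$ contains a metric of constant positive scalar curvature. This is the scalar-flat version of the theorem of Tian–Yau and Bando–Kobayashi.

## 1 Introduction

This note is about complete scalar-flat Kähler metrics on affine manifolds. We show that a continuity path converges as long as one length scale stays bounded, and then we bound that scale.

Let $D$ be a smooth ample divisor in a projective manifold $\bar X$. Tian–Yau [TY] and Bando–Kobayashi [BK] proved that $\bar X\setminus D$ has a complete Ricci-flat Kähler metric if $c_1(\bar X)=a[D]$ with $a>1$ and $D$ is Kähler–Einstein. These metrics are asymptotically conical (AC); see Conlon–Hein [CH].

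If $c_1(\bar X)$ is not proportional to $[D]$, no Ricci-flat Kähler metric exists on $\bar X\setminus D$. However, a metric of constant positive scalar curvature in $c_1(N_D)$ still gives a scalar-flat cone at infinity. The problem is whether this cone can be filled in by a scalar-flat metric. The closest earlier work we know is Aoi's [Ao]. He obtains such a metric under further hypotheses on the dimension, the holomorphic vector fields, the size of the scalar curvature of $D$ and the positivity of $-K_{\bar X}$.

Other constructions of scalar-flat AC metrics use an explicit ansatz [HS] or concern flat cones [LV, HV]. For flat cones, uniqueness is treated in [Yao]. Many scalar-flat cones are constructed in [ALP].

Throughout the note we make the following assumption.

**(H)** $\bar X$ is a projective manifold of dimension $n\ge3$, $D$ is an effective ample divisor, not necessarily smooth, and $X=\bar X\setminus\operatorname{supp}D$. The form $\omega_0$ is an AC Kähler form on $X$ whose class is restricted from $H^{1,1}(\bar X,\mathbb R)$. Its asymptotic cone $(V,\omega_V)$, with radius $r$, is scalar-flat.

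After a change of potential (Lemma 2.1), the scalar curvature $S(\omega_0)$ is $O(r^{-2n-1})$. Fix $\Lambda>0$ with $\chi=\Lambda\omega_0+\operatorname{Ric}(\omega_0)\ge\omega_0$. We use the following version of Chen's path [Ch2]:
$$S(\omega)=s\,(\operatorname{tr}_\omega\chi-n\Lambda),\qquad \omega=\omega_0+dd^c\varphi .\tag{1.1}$$
It has a maximal branch of decaying solutions $\varphi_s$, $s\in(s_*,1]$, with $s_*\geq 0$ and $\varphi_1=0$. Put $h=\log(\omega^n/\omega_0^n)-s\Lambda\varphi$ and fix a large constant $R_*$. The *scale* of a solution is the least $R\ge R_*$ such that
$$\sup_X|\varphi|\le R^2,\qquad |h|\le1\ \text{ on }\{r\ge R\}.\tag{1.2}$$

**Theorem 1.** *If the scale is bounded along the branch, then $s_*=0$. Along a sequence $s\to0$, the potentials $\varphi_s$ converge smoothly to a function $\varphi$ with $\nabla^k\varphi=O(r^{2-n-k})$ for all $k$, and $\omega_0+dd^c\varphi$ is a scalar-flat Kähler form.*

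To bound the scale we use the general outline by which Chen and Wang [CW], following Chen–LeBrun–Weber [CLW], bounded curvature along the Kähler–Ricci flow. They rescale where the estimate fails and rule out the resulting bubble. Here the bad scale is large instead of small, and the convexity of the K-energy rules out a nontrivial bubble.

**Theorem 2.** *Suppose the scales $R_j$ of $\varphi_{s_j}$ tend to infinity. Along a subsequence, the forms $R_j^{-2}\omega_j$ converge on $V$, as currents, to an exact form $\omega_V+dd^c\varphi_\infty$ with $\varphi_\infty$ bounded, and no volume concentrates at the vertex. Moreover, $\varphi_\infty=0$ and $h_j\to0$ locally uniformly on $V$.*

It remains to exclude a deep well of the potential which shrinks to the vertex. This is possible because $X$ is Stein.

**Theorem 3.** *Under (H), the scale is bounded along the branch.*

Theorems 1 and 3 together give our main result.

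**Corollary 1.** *Under (H), the class $[\omega_0]$ contains a complete scalar-flat AC Kähler metric with asymptotic cone $(V,\omega_V)$.*

The cone need not be Ricci-flat, $\mathbb Q$-Gorenstein or regular. Its scalar-flatness is clearly necessary. In particular, the problem above has an affirmative answer for $n\geq3$ with no further hypothesis.

**Corollary 2.** *Let $D$ be a smooth ample divisor in a projective manifold $\bar X$ of dimension $n\ge3$. Suppose $2\pi c_1(N_D)$ contains a Kähler metric of constant positive scalar curvature. Then every class on $\bar X\setminus D$ restricted from $H^{1,1}(\bar X,\mathbb R)$, including zero, contains a complete scalar-flat AC Kähler metric.*

Several tools come from the compact theory. The second order estimates adapt those of Chen–Cheng [CC], with a logarithmic weight in the manner of Tsuji [Ts]. The monotonicity of the K-energy along a path is an idea of Bando–Mabuchi [BM]. The use of perturbed metrics to exploit convexity is modelled on Berman–Berndtsson [BB].

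Section 2 fixes notation and collects preliminary facts. Sections 3, 4 and 5 prove Theorems 1, 2 and 3 in turn.

## 2 Setup and notation

We write $dd^c=\sqrt{-1}\partial\bar\partial$, $\Delta_\omega=\operatorname{tr}_\omega dd^c$, $S(\omega)=\operatorname{tr}_\omega\operatorname{Ric}(\omega)$ and $\mathcal Du=(u_{\bar i\bar j})$. Subscripts $0$ and $V$ refer to $\omega_0$ and $\omega_V$, and $\omega_\varphi=\omega_0+dd^c\varphi$. Unmarked norms on $X$ are taken with $\omega_0$. We fix a cutoff $\zeta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and we put
$$p=\frac{2n}{n-2}.$$

The cone is $V=(0,\infty)\times Y$, where $Y$ is closed and connected, with Kähler metric $dr^2+r^2g_Y$. Thus $\omega_V=\frac12dd^cr^2$. Since $S(\omega_V)=0$, the linearization of $-S$ at $\omega_V$ is the real operator
$$L=\Delta_V^2+\langle\operatorname{Ric}_V,dd^c\,\cdot\,\rangle=\mathcal D^*\mathcal D .$$

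A tensor lies in $C^\infty_\beta$ if its $k$-th derivative is $O(r^{\beta-k})$ for every $k$. The AC condition means that the complement of a compact set in $X$ is identified with $\{r>r_0\}\subset V$ so that the metrics and complex structures differ by tensors in $C^\infty_{-\tau}$, for some $\tau\in(0,1]$. We extend $r$ smoothly to $X$, with $1\le r\le r_0$ on the compact part, and we take $R_*>r_0$.

We use three standard facts.

- Each $x\in X$ has a holomorphic chart of radius $c\,r(x)$ in which the rescaled metric is uniformly equivalent to the flat one, with uniform bounds on all derivatives.
- The Sobolev inequality $\|u\|_{2n/(n-1)}\le C\|\nabla u\|_2$ holds on $X$ [He]. Applied also to powers of $|u|$ and to $|\nabla u|$, it gives $\|u\|_p\le C\|\nabla^2u\|_2$.
- A homogeneous elliptic operator on $V$ is invertible on the Sobolev and Hölder spaces of weight $\beta$, unless it annihilates some $r^a\phi(y)\ne0$ with $\operatorname{Re}a=\beta$. The excluded weights form a discrete set [LM].

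**Lemma 2.1.** *After decreasing $\tau$ and adding to $\omega_0$ the $dd^c$ of a function in $C^\infty_{2-\tau}$, we have $S_0\in C^\infty_{-2n-1}$.*

*Proof.* Decrease $\tau$ so that $2-\tau$ is not excluded for $L$. Suppose $S_0\in C^\infty_{-2-b}$, where $b\ge\tau$ and $2-b$ is not excluded. Solve $Lu=S_0$ for large $r$ with $u\in C^\infty_{2-b}$, and cut $u$ off so far out that $\omega_u>0$. Then $S(\omega_u)\in C^\infty_{-2-b-\tau}$. Start with $b=\tau$ and repeat, increasing $b$ by at least $\tau/2$ each time. ∎

**Lemma 2.2.** *There is a smooth strictly plurisubharmonic function $\ell$ on $X$, equal to $N(\log r^2+r^{-\tau/2})$ for large $r$, such that*
$$|\mathrm{Rm}_0(v,\bar v,w,\bar w)|\le \ell_{v\bar v}|w|^2,\qquad \pm\operatorname{Ric}_0\le dd^c\ell,\qquad |S_0|\,\omega_0\le dd^c\ell .$$

*Proof.* On $V$, both $\mathrm{Rm}_V$ and $dd^c\log r^2$ are annihilated by the radial complex line. On its orthogonal complement, $dd^c\log r^2=2r^{-2}\omega_V$. So for large $r$ the Levi form of $\log r^2+r^{-\tau/2}$ dominates a multiple of $\mathrm{Rm}_V$ in the required sense. It also dominates $c\,r^{-2-\tau/2}\omega_V$, which absorbs the errors $O(r^{-2-\tau})$ made in passing to $X$.

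Take a regularized maximum with a constant. Add a small multiple of a strictly plurisubharmonic function on $X$, cut off far out. Then multiply by a large $N$. ∎

For functions on $V$, put $\|v\|_*^2=\int_V(|\nabla^2v|^2+r^{-2}|\nabla v|^2+r^{-4}v^2)$.

**Lemma 2.3.** *For real $v\in C_c^\infty(V)$,*
$$\int_V(\Delta_Vv)^2\ge c\|v\|_*^2,\qquad \int_V vLv\ge c\|v\|_*^2 .$$
*Moreover, $L(C_c^\infty(V))$ is dense in $L^{p'}(V)$, where $1/p+1/p'=1$.*

*Proof.* The norm $\|\cdot\|_*$ has weight $2-n$. Homogeneous harmonic functions have real degree outside $(2-2n,0)$, and this gives the first inequality.

A nonnegative symmetric isomorphism from a Hilbert space to its dual is coercive. So for the second inequality it suffices to show that $2-n$ is not excluded for $L$.

Let $u=r^a\phi$ with $\operatorname{Re}a=2-n$ and $Lu=0$. The integral of $|\mathcal Du|^2$ over $\{1\le r\le e^T\}$ is proportional to $T$. By integration by parts it is also bounded, so $\mathcal Du=0$. Since $L$ is real, $\mathcal D\bar u=0$ as well.

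Let $Z=(r\partial_r)^{1,0}$. Then $\nabla_ZZ=Z$, so $Z^2u=Zu$ and $\bar Z^2u=\bar Zu$. As $Z$ and $\bar Z$ commute and $(Z+\bar Z)u=au$, we get $a(a-1)(a-2)u=0$. Hence $u=0$.

Finally, suppose $\xi\in L^p(V)$ and $L\xi=0$. Elliptic estimates give $\nabla^k\xi=o(r^{2-n-k})$ as $r\to0$ and as $r\to\infty$. For dyadic cutoffs $\vartheta$ exhausting $V$, it follows that $\int\vartheta\xi\,L(\vartheta\xi)\to0$. So $\xi=0$, and density follows from the Hahn–Banach theorem. ∎

We now set up the path. Write
$$\lambda=s\Lambda,\qquad t=1-s,\qquad F=\log(\omega^n/\omega_0^n),\qquad\Delta=\Delta_\omega .$$
Equation (1.1) becomes
$$F=\lambda\varphi+h,\qquad \Delta h=t\operatorname{tr}_\omega\operatorname{Ric}_0 .\tag{2.1}$$

Fix a large integer $k$. Let $\dot H^1=\{u\in L^{2n/(n-1)}:\nabla u\in L^2\}$, and set
$$\mathcal X=\{u\in\dot H^1:\nabla u\in H^k\},\qquad \mathcal Y=(\dot H^1)^*\cap H^{k-3}.$$
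Every $u\in\mathcal X$ tends to zero at infinity together with its first four derivatives, and $\zeta(r/\rho)u\to u$ in $\mathcal X$ as $\rho\to\infty$. For Kähler potentials $\varphi\in\mathcal X$ define
$$\mathcal E_s(\varphi)=e\,\omega^n=n(dd^ch-t\operatorname{Ric}_0)\wedge\omega^{n-1},\qquad e=s(\operatorname{tr}_\omega\chi-n\Lambda)-S(\omega).$$
The form $\mathcal E_s(\varphi)+tS_0\omega_0^n$ is the exterior derivative of an $H^{k-2}$ form depending smoothly on $(s,\varphi)$. So $\mathcal E$ is a smooth map into $\mathcal Y$. The K-energy
$$\mathcal M(\varphi)=\int_0^1\langle\varphi,\mathcal E_0(\theta\varphi)\rangle\,d\theta$$
is therefore smooth. Its derivative is $\mathcal E_0$, by the usual computation for compactly supported potentials and by density.

**Lemma 2.4.** *At a solution with $s>0$, the map $D\mathcal E_s:\mathcal X\to\mathcal Y$ is invertible. Along the resulting maximal branch through $\varphi_1=0$, we have $\mathcal M(\varphi_s)\le0$.*

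*Proof.* At any potential, $D\mathcal E_s$ is symmetric, and integration by parts gives the second variation formula
$$\langle u,D\mathcal E_s u\rangle=\int_X\big(|\mathcal Du|_\omega^2+s\,\chi(\nabla u,\bar\nabla u)-e\,|\partial u|_\omega^2\big)\omega^n .\tag{2.2}$$
A solution is smooth with bounded derivatives, and it has $e=0$. By Bochner's formula, (2.2) is then comparable to $\|\nabla^2u\|_2^2+\|\nabla u\|_2^2$. The Lax–Milgram theorem gives a unique weak solution for each right side in $\mathcal Y$. The operator annihilates constants, so interior estimates summed over unit balls place this solution in $\mathcal X$.

Write $\mathcal E_s=\mathcal E_0+s\mathcal N$. Along the branch $D\mathcal E_s\dot\varphi=-\mathcal N$, and hence
$$\frac d{ds}\mathcal M(\varphi_s)=-s\langle\dot\varphi,\mathcal N\rangle=s\langle\dot\varphi,D\mathcal E_s\dot\varphi\rangle\ge0 .$$
Since $\mathcal M(\varphi_1)=0$, the claim follows. ∎

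The next proposition transfers to $X$ results of Chen [Ch1], Berndtsson [Be] and Berman–Berndtsson [BB].

**Proposition 2.1.** *Let $\psi,\varphi\in C_c^\infty(X)$ be Kähler potentials. There is a continuous compactly supported function $\xi$ such that*

1. $-\|\varphi-\psi\|_\infty\le\xi\le\varphi-\psi$;
2. $\int\xi\,S(\omega_\psi)\,\omega_\psi^n\ge\mathcal M(\psi)-\mathcal M(\varphi)$;
3. $\int f(\xi)\,\omega_\psi^n\ge\int f(\varphi-\psi)\,\omega_\varphi^n$ *for every continuous nondecreasing $f$ with $f(0)=0$.*

*In particular,*
$$\int|\xi|^p\omega_\psi^n\le\int|\varphi-\psi|^p(\omega_\psi^n+\omega_\varphi^n).\tag{2.3}$$

*Proof.* Put $b=-\|\varphi-\psi\|_\infty\zeta(r/\rho)$. Take $\rho$ so large that $\{r\le\rho\}$ contains both supports and $\omega_\psi+dd^cb>0$.

Since $D$ is ample, some Kähler form $\Theta$ on $\bar X$ equals $dd^cG$ on $X$, where $G$ is an exhaustion. Since $X$ is Stein, $\omega_0=\alpha+dd^cG_0$ for a closed $(1,1)$-form $\alpha$ on $\bar X$. Choose $c$ with $\{r\le3\rho\}\subset\{G\le c-1\}$. For large $A$, the form
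$$\alpha+dd^c\max\nolimits_{\rm reg}\big(G_0,A(G-c)\big)\quad\text{on }\{G\le c+1\},$$
extended by $\alpha+A\Theta$, is a Kähler form $\bar\omega$ on $\bar X$. It equals $\omega_0$ on $\{r\le3\rho\}$.

Let $u_\theta$, $0\le\theta\le1$, be the weak geodesic from $\psi$ to $\varphi$ on $(\bar X,\bar\omega)$. It is convex in $\theta$, it is the largest subgeodesic below these boundary values, and it is the $C^1$ limit of smooth $\epsilon$-geodesics [Ch1]. Therefore
$$\max\big(\psi+b,\ \psi-\theta\|\varphi-\psi\|_\infty\big)\le u_\theta\le(1-\theta)\psi+\theta\varphi .$$
So $u_\theta$ vanishes outside $\{r\le2\rho\}$, the function $\xi=\dot u_0$ satisfies (1), and $\dot u_1\ge\varphi-\psi$.

Along an $\epsilon$-geodesic, $\frac d{d\theta}\int f(\dot u)\bar\omega_u^n=O(\epsilon)$ for $f\in C^1$. Hence $\int f(\dot u_0)\omega_\psi^n=\int f(\dot u_1)\omega_\varphi^n$, which gives (3).

By [BB], the K-energy of $\bar X$ is convex along $u_\theta$, with initial slope at least $\int\xi(\bar S-S(\omega_\psi))\omega_\psi^n$. Here $\bar S$ is the average scalar curvature of $\bar\omega$. At the endpoints, this K-energy equals $\mathcal M+\bar SE$, where $E$ is the Monge–Ampère energy. As $E$ is affine along $u_\theta$ with slope $\int\xi\,\omega_\psi^n$, we get (2).

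For (2.3), use (1) on the positive part of $\xi$, and (3) with $f(x)=-(x_-)^p$ on the negative part. ∎

## 3 Convergence of the Path when the Scale is Bounded

In this section we prove Theorem 1. The estimates are stated for arbitrary scale, because Section 4 needs them as well.

Let $\varphi\in\mathcal X$ solve (2.1), with scale $R$. Constants are independent of $\varphi$, $s$ and $R$. Put
$$\sigma=(\lambda+R^{-2})^{-1/2},\qquad \ell_R=\ell-N\log(R^2+r^2).$$
Then $c\le\sigma\le R$, the function $\ell_R$ tends to $0$ at infinity, and
$$\ell_R=-N\log(1+R^2/r^2)+O(1),\qquad dd^c\ell_R\ge dd^c\ell-C_0R^{-2}\omega_0 .\tag{3.1}$$

**Lemma 3.1.** *We have $|h|\le C-\ell_R$ and $\lambda|\varphi|\le C-\ell_R$. Hence $|F|\le C-2\ell_R$.*

*Proof.* By (2.1) and Lemma 2.2, $\Delta(\ell\pm h)\ge0$. The maximum principle on $\{r\le R\}$ and (1.2) give the bound on $h$.

If $\lambda R^2\le2C_0$, the bound on $\lambda\varphi$ follows from (1.2). Otherwise $\lambda^{-1}dd^c\ell_R\ge-\omega_0/2$. At a negative minimum of $\lambda\varphi-\ell_R$ we then have $\omega\ge\omega_0/2$, so $\lambda\varphi=F-h\ge\ell_R-C$ there. At a positive maximum of $\lambda\varphi+\ell_R$ we have $\omega\le2\omega_0$, so $\lambda\varphi\le C-\ell_R$ there. ∎

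**Proposition 3.1.** *For each $\delta\in(0,1)$ and $m\ge0$, on $\{r\ge\delta R\}$ we have*
$$C_\delta^{-1}\omega_0\le\omega\le C_\delta\,\omega_0,\qquad|\nabla^m\varphi|\le C_{\delta,m}\,\sigma^{2-m}.$$

*Proof.* Put $T=\operatorname{tr}_{\omega_0}\omega$ and $P=\operatorname{tr}_\omega\omega_0$. Fix $x_0$ with $r(x_0)\ge\delta R$.

*Step 1. An integral bound.* Choose a smooth $\gamma\ge0$ with bounded gradient such that
$$|\gamma-d(x_0,\cdot)/\sigma|\le C,\qquad dd^c\gamma\le C_1\sigma^{-2}\omega_0 .$$
To construct it, mollify the distance at scale $\sigma$ on $\{r\ge\sigma\}$ and make it constant on $\{r\le\sigma\}$. Note that $\int e^{-\gamma}\omega_0^n\le C\sigma^{2n}$.

Let $A_1=C_1+1$, $K=A_1+3$ and $A_2=A_1+KC_0$. Define
$$u=(A_1\lambda+A_2R^{-2})\varphi+\gamma-K\ell_R .$$
By Lemma 3.1 and (3.1),
$$u\ge\gamma-C,\qquad dd^cu\le\sigma^{-2}(C\omega-\omega_0)-3\,dd^c\ell .\tag{3.2}$$

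Let $\mu_i$ be the eigenvalues of $\omega$ with respect to $\omega_0$. The Aubin–Yau inequality and Lemma 2.2 give
$$\Delta\log T\ge\frac1T\Big(\Delta_0F-S_0+\sum_{i,j}\frac{\mu_j}{\mu_i}(\mathrm{Rm}_0)_{i\bar ij\bar j}\Big)\ge\frac{\Delta_0F}{T}-2\Delta\ell .$$
Also $\Delta F\le\Delta\ell+n\lambda$ by (2.1). Put $q=4n(n-1)$ and $v=Te^{-q(F+u)}$. Then
$$\Delta\log v\ge T^{-1}\Delta_0F+q\sigma^{-2}(P-C).\tag{3.3}$$

Let $Q=(q-1)F+qu$, so that $T^{-1}v\,\omega^n=e^{-Q}\omega_0^n$. By (3.2),
$$(q-1)\Delta_0F\ge\Delta_0Q-C\sigma^{-2}T .$$
Since $v$ decays exponentially, we may integrate by parts:
$$\begin{aligned}\int v^{q-1}e^{-Q}\Delta_0Q\,\omega_0^n&=\int v^{q-1}e^{-Q}\big(|\partial Q|^2-(q-1)\operatorname{Re}\langle\partial\log v,\partial Q\rangle\big)\omega_0^n\\&\ge-\frac{(q-1)^2}4\int v^q|\partial\log v|_\omega^2\,\omega^n .\end{aligned}$$
The last step uses $|\cdot|^2\le T|\cdot|^2_\omega$ on one-forms.

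Now integrate (3.3) against $v^q\omega^n$. The left side becomes $-q\int v^q|\partial\log v|_\omega^2\omega^n$. Since $q\ge(q-1)/4$, we obtain $\int v^q(P-C_2)\omega^n\le0$. Hence
$$\int v^q\omega^n\le(C_2+1)\int_{\{P\le C_2+1\}}v^q\omega^n .$$
On the last set, $F\ge-C$ and $T\le e^FP^{n-1}\le Ce^F$. So there
$$v^qe^F\le Ce^{(1+q-q^2)F-q^2u}\le Ce^{-\gamma}.$$
Thus $\int v^q\omega^n\le C\sigma^{2n}$.

*Step 2. A pointwise bound.* Rescale a chart of radius $c\delta\sigma$ about $x_0$ to the ball $B_2\subset\mathbb C^n$. Constants may now depend on $\delta$. On $B_2$ the rescaled $\varphi$ and $\lambda$, and also $F$, $h$ and $u$, are bounded. From now on let $P$ be the $\omega$-trace of the flat metric. Step 1 gives $\|P\|_{L^{4n}}\le C$, and $P\ge c$ since $F$ is bounded.

The bounded function $H=h+t\log\det g_0$ satisfies $\Delta H=0$, and $|\operatorname{Ric}(\omega)+dd^cH|_\omega\le CP$. Put $W=e^{H/2}|\partial H|_\omega^2$. The Bochner and Chern–Lu formulas give
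$$\Delta W\ge e^{H/2}\big(|H_{ij}+\tfrac12H_iH_j|_\omega^2+|H_{i\bar j}|_\omega^2\big)-CPW,\qquad\Delta P\ge-|H_{i\bar j}|_\omega P-CP^2 .$$
So $U=W+P$ satisfies $\Delta U\ge-CPU$. Caccioppoli's inequality for $H$ gives $\int_{B_1}U\le C$.

Let $w=(1-|z|^2)^{8n}U$ on $B_1$. On the upper contact set of $w$ we have $|Dw|\le w/(1-|z|)$. Therefore, on that set,
$$\Delta w\ge-CP(1-|z|^2)^{-2}w=-CP\,U^{1/(4n)}w^{1-1/(4n)} .$$
The coefficient matrix of $\Delta$ has determinant bounded below. Alexandrov's maximum principle [GT, §9.1] yields
$$(\sup w)^{1/(4n)}\le C\|PU^{1/(4n)}\|_{L^{2n}}\le C\|P\|_{L^{4n}}\|U\|_{L^1}^{1/(4n)}\le C .$$

So on $B_{1/2}$ the metric $\omega$ is uniformly equivalent to the flat one, and $H$, $\varphi$ and $F$ are uniformly Lipschitz. A solution of the complex Monge–Ampère equation with bounded Laplacian and positive Hölder right side satisfies an interior $C^{2,\alpha}$ estimate [Wa]. Schauder estimates, applied alternately to the two equations (2.1), bound all higher derivatives. ∎

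**Lemma 3.2.** *Given $\delta,\epsilon>0$, there is $K$ such that $\sigma^{-1}|\nabla\varphi|+|\nabla^2\varphi|\le\epsilon$ on $\{r\ge\max(\delta R,K\sigma)\}$.*

*Proof.* Otherwise, rescale a sequence of counterexamples by $\sigma$. Proposition 3.1 gives a limit on flat $\mathbb C^n$ in which $\varphi$ is nonconstant, $\varphi$ and all its derivatives are bounded, and $\omega$ is uniformly equivalent to the flat metric. The limit satisfies
$$\log\det(\delta_{ij}+\varphi_{i\bar j})=\lambda'\varphi+h,\qquad\Delta h=0,\qquad\lambda'\ge0 .$$
The bounded function $h$ is constant by Harnack's inequality. Evaluating the first equation at almost extremal points of $\varphi$ gives
$$\lambda'\sup\varphi+h\le0\le\lambda'\inf\varphi+h .$$
So its right side vanishes. Then $\varphi$ is a bounded solution of a uniformly elliptic equation $a^{i\bar j}\varphi_{i\bar j}=0$. It is therefore constant, a contradiction. ∎

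**Lemma 3.3.** *We have*
$$\|\varphi\|_{L^p(X)}\le CR^n,\qquad\|\lambda\varphi\|_{L^{2n/(n-1)}(\{r\ge R\})}\le CR^{n-1}.$$
*For each $\epsilon>0$ there is $K_\epsilon$ such that $|\varphi|\le\epsilon R^2$ on $\{r\ge K_\epsilon R\}$.*

*Proof.* Fix a small $\epsilon_0$. By Lemma 3.2, choose $K$ so that $|\nabla^2\varphi|+r^{-\tau}\le\epsilon_0$ on $\{r\ge KR\}$. Let $\vartheta=1-\zeta(r/(KR))$ and $v=\vartheta\varphi$. Since $\varphi\in\mathcal X$, the norm $\|v\|_*$ is finite. Pairing $\mathcal E_s(\varphi)=0$ with $\vartheta v$ gives
$$\begin{aligned}\int F\Delta(\vartheta v)\,\omega^n-tn\int\vartheta v\operatorname{Ric}_0\wedge(\omega^{n-1}-\omega_0^{n-1})+\lambda\int|\partial v|_\omega^2\,\omega^n&\\=\lambda\int\varphi^2|\partial\vartheta|_\omega^2\,\omega^n+t\int\vartheta vS_0\,\omega_0^n&.\end{aligned}$$
By Proposition 3.1, the right side is at most $C_K\sigma^2R^{2n-2}$. The same proposition gives
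$$\vartheta\,dd^c\varphi=dd^cv+O(\sigma/R),\qquad dd^c(\vartheta v)=\vartheta\big(dd^cv+O(\sigma/R)\big)+O(\sigma^2/R^2),$$
with errors supported in $\{KR\le r\le2KR\}$. We also have $F=\Delta_0\varphi+O(\epsilon_0|dd^c\varphi|)$ on the support of $v$, and
$$n(n-1)\operatorname{Ric}_V\wedge\,dd^cv\wedge\omega_V^{n-2}=-\langle\operatorname{Ric}_V,dd^cv\rangle\,\omega_V^n .$$
So the first two terms on the left add up to
$$(1-t)\int_V(\Delta_Vv)^2\,\omega_V^n+t\int_V|\mathcal Dv|^2\,\omega_V^n,$$
with an error of at most $C\epsilon_0\|v\|_*^2+C_K\sigma R^{n-1}\|v\|_*+C_K\sigma^2R^{2n-2}$. For small $\epsilon_0$, Lemma 2.3 yields
$$\|v\|_*^2+\lambda\|\nabla v\|_2^2\le C\sigma^2R^{2n-2}.$$
Since $\sigma\le R$ and $\lambda\sigma^2\le1$, the Sobolev inequalities give both integral bounds on $\{r\geq 2KR\}$. On the remaining region they follow from (1.2) and Lemma 3.1.

For the last claim, suppose $|\varphi(x)|>\epsilon R^2$. By Lemma 3.2, $|\varphi|>\epsilon R^2/2$ on a ball about $x$ whose radius, divided by $R$, tends to infinity with $r(x)/R$. The $L^p$ bound therefore bounds $r(x)/R$. ∎

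*Proof of Theorem 1.* Suppose $R\le R_1$ along the branch. With $\delta=1/R_1$, Proposition 3.1 applies on all of $X$. By Lemma 3.3, the potentials tend to zero at infinity uniformly in $s$. So the branch is precompact in $C^m(X)$ for every $m$, and its metrics are uniformly equivalent to $\omega_0$. Choose $s_j\downarrow s_*$ such that $\varphi_j=\varphi_{s_j}$ converges in all these norms to some $\varphi$.

Suppose $s_*>0$. For large $i$ and $j$, the function $e$ associated with $\mathcal E_{s_i}$ is uniformly small on the segment from $\varphi_j$ to $\varphi_i$. So (2.2) is uniformly coercive on this segment. We have
$$\mathcal E_{s_i}(\varphi_i)-\mathcal E_{s_i}(\varphi_j)=(s_j-s_i)\mathcal N(\varphi_j).$$
Pairing with $\varphi_i-\varphi_j$ and using interior estimates gives
$$\|\varphi_i-\varphi_j\|_{\mathcal X}\le C|s_i-s_j|\,(1+\|\varphi_j\|_{\mathcal X}).$$
The sequence is thus bounded in $\mathcal X$, and then Cauchy. Lemma 2.4 extends the branch past $s_*$, a contradiction.

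Hence $s_*=0$, $S(\omega_\varphi)=0$ and $\varphi\in L^p$. Now $\lambda=0$, and $\varphi$, $F$ and $P$ are bounded. So Step 2 of Proposition 3.1 applies in charts of radius $c\,r(x)$, and it gives $\omega_\varphi\in C^\infty_0$.

The identity $S(\omega_\varphi)-S(\omega_0)=-S_0$ is then a linear, uniformly elliptic, fourth order equation for $\varphi$, with scale invariant bounds on its coefficients. Interior estimates and $\varphi\in L^p$ give $\varphi\in C^\infty_{2-n}$. ∎

## 4 Properties of Bubbles

In this section we prove Theorem 2. Let $\varphi_j=\varphi_{s_j}$ have scales $R_j\to\infty$.

A tilde denotes rescaling. Lengths are divided by $R_j$, forms and potentials by $R_j^2$, and $\mathcal M$ by $R_j^{2n}$. The functions $F_j$ and $h_j$ are unchanged. Dilation identifies $\{\tilde r>r_0/R_j\}$ with a subset of $V$, and the rescaled reference structures converge smoothly to those of $V$.

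By Proposition 3.1 and Lemma 3.3, a subsequence of $\tilde\varphi_j$ converges in $C^1_{\rm loc}(V)$, and uniformly on each set $\{\tilde r\ge\delta\}$. The limit $\varphi_\infty$ satisfies $|\varphi_\infty|\le1$.

**Definition 4.1.** The exact form $dd^c(\frac12r^2+\varphi_\infty)$ on $V$ is called a *bubble*.

The first restriction on a bubble is a volume bound.

**Proposition 4.1.** *We have $\int_{\{\tilde r\le2\}}\tilde\omega_j^n\le C$. For small $\delta$,*
$$\int_{\{\tilde r\le\delta\}}\tilde\omega_j^n\le\frac{C}{\log(1/\delta)} .$$

*Proof.* We omit $j$ and do not rescale. Stokes' theorem and Proposition 3.1 give
$$\int_{\{r\le2R\}}\omega^i\wedge\omega_0^{n-i}\le CR^{2n},\qquad0\le i\le n .$$
Let $b=\zeta(r/R)(\ell_R-C)$, with $C$ so large that $b\le0$. Then $dd^cb\ge-CR^{-2}\omega_0$. Since $0\le\varphi+R^2\le2R^2$,
$$\int(-b)(\omega^n-\omega_0^n)=\sum_{i=0}^{n-1}\int(\varphi+R^2)(-dd^cb)\wedge\omega^i\wedge\omega_0^{n-1-i}\le CR^{2n}.$$
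By (3.1), $\int(-b)\omega_0^n\le CR^{2n}$, and $-b\ge2N\log(1/\delta)-C$ on $\{r\le\delta R\}$. ∎

By Lemma 2.4, $\mathcal M(\varphi_j)\le0$. Cutting $\varphi_j$ off sufficiently far out gives a compactly supported Kähler potential $\varphi_j'$ such that
$$\mathcal M(\varphi_j')\le1,\qquad|\varphi_j'|\le|\varphi_j|,\qquad\omega_{\varphi_j'}\le2\omega_j,\qquad\varphi_j'=\varphi_j\ \text{ on }\{\tilde r\le j\}.$$

**Lemma 4.1.** *Let $\mu\in C_c^\infty(V)$. There are compactly supported Kähler potentials $\psi_j$, with $\tilde\psi_j\to0$ and $|dd^c\psi_j|\to0$ uniformly, such that the functions $\xi_j$ given by Proposition 2.1 for $(\psi_j,\varphi_j')$ satisfy*
$$\liminf_{j\to\infty}\int_V\tilde\xi_j\,\mu\,\omega_V^n\ge0 .$$

*Proof.* Given $\epsilon>0$, Lemma 2.3 provides $w\in C_c^\infty(V)$ with $\|Lw+\mu\|_{p'}\le\epsilon$. Take $\tilde\psi_j=aw$, where $a>0$ is small depending on $w$.

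We have $|\tilde\xi_j|\le2$. By (2.3), Lemma 3.3 and Propositions 3.1 and 4.1, we also have $\|\tilde\xi_j\|_p\le C$, with $C$ independent of $w$.

On the support of $w$, the rescaled scalar curvature of $\omega_{\psi_j}$ is $-aLw+O(a^2)+o(1)$ as $j\to\infty$. Off this support, its integral in absolute value is $O(R_j^{2-2n})$. Finally, $\tilde{\mathcal M}(\psi_j)=O(a^2)+o(1)$. So Proposition 2.1(2) gives
$$\liminf_{j\to\infty}\int_V\tilde\xi_j\,\mu\,\omega_V^n\ge-C\epsilon-C_wa .$$
Let $a$ and then $\epsilon$ tend to zero, and take a diagonal sequence. ∎

**Proposition 4.2.** *Every bubble has $\varphi_\infty=0$.*

*Proof.* Apply Lemma 4.1 with $\mu\ge0$. Since $\xi_j\le\varphi_j'-\psi_j$, we get $\int\varphi_\infty\mu\,\omega_V^n\ge0$. Hence $\varphi_\infty\ge0$.

Now consider any sequence produced by Lemma 4.1, and let $\epsilon>0$. By Proposition 2.1(3),
$$\int(\tilde\xi_j+\epsilon)_-\,\tilde\omega_{\psi_j}^n\le\int(\tilde\varphi_j'-\tilde\psi_j+\epsilon)_-\,\tilde\omega_{\varphi_j'}^n .$$
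The integrand on the right is bounded. Since $\varphi_\infty\ge0$, for every $\delta$ it is eventually supported in $\{\tilde r\le\delta\}$. By Proposition 4.1 the integral tends to zero. Therefore
$$(\tilde\xi_j)_-\to0\quad\text{in }L^1_{\rm loc}(V).\tag{4.1}$$

Suppose $\varphi_\infty>2c>0$ on some ball. By Propositions 2.1(3) and 3.1, there is $c'>0$, independent of $\mu$, such that for large $j$
$$\int(\tilde\xi_j-c)_+\,\tilde\omega_{\psi_j}^n\ge\int(\tilde\varphi_j'-\tilde\psi_j-c)_+\,\tilde\omega_{\varphi_j'}^n\ge2c' .$$
The integrand on the left is at most $2$. By Lemma 3.3, it vanishes outside a fixed set $\{\tilde r\le K\}$. Choose $\delta$ so small that $\{\tilde r\le\delta\}$ contributes at most $c'$.

Now take $\mu\le0$ with $\mu=-1$ on $\{\delta\le\tilde r\le K\}$. With (4.1) we get
$$\limsup_{j\to\infty}\int_V\tilde\xi_j\,\mu\,\omega_V^n\le-c',$$
which contradicts Lemma 4.1. ∎

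**Proposition 4.3.** *The functions $h_j$ tend to zero locally uniformly on $V$.*

*Proof.* After passing to subsequences, there are two cases.

*Case 1. $\lambda_jR_j^2$ is bounded.* Then $\sigma_j$ is comparable to $R_j$, so $\tilde\varphi_j\to0$ smoothly on compact sets. Hence $h_j=F_j-\lambda_jR_j^2\tilde\varphi_j\to0$.

*Case 2. $\lambda_jR_j^2\to\infty$.* Then $\sigma_j/R_j\to0$. By Lemma 3.2, $\tilde\omega_j\to\omega_V$ and $F_j\to0$ locally uniformly. Since $V$ is scalar-flat, the right side of the rescaled equation (2.1) for $h_j$ tends to zero.

By the De Giorgi–Nash estimate, a subsequence of $h_j$ converges locally uniformly, and weakly in $H^1_{\rm loc}$, to a harmonic function $h_\infty$ on $V$. By Lemma 3.1, it grows at most logarithmically at the vertex. Since $h_j+\lambda_j\varphi_j\to0$, Lemma 3.3 shows that $h_\infty\in L^{2n/(n-1)}(\{r\ge1\})$, so $h_\infty$ tends to zero at infinity. The maximum principle gives $|h_\infty|\le\epsilon r^{2-2n}$ for every $\epsilon>0$. ∎

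Propositions 4.1, 4.2 and 4.3 together prove Theorem 2.

## 5 Bounding the Scale on Affine Manifolds

We now prove Theorem 3. The first step shows that a potential of bounded K-energy cannot be very negative on the whole of a large fixed compact set.

**Lemma 5.1.** *For each $\eta>0$ there are $r_1$ and $C_\eta$ such that every Kähler potential $\varphi\in C^\infty_c(X)$ with $\mathcal M(\varphi)\le1$ satisfies*
$$\max_{\{r\le r_1\}}\varphi\ge-\eta\|\varphi\|_\infty-C_\eta .$$

*Proof.* Fix a nonzero smooth function $g(r)\ge0$ supported in $(1,2)$. The form $\operatorname{Ric}_V$ is trace-free and vanishes on the radial complex line. So $L=\Delta_V^2$ on radial functions, where $\Delta_V$ acts as it does on $\mathbb R^{2n}$. Hence there is a radial solution of $Lw=-g$ with
$$w=c_0+c_1r^2\ \ (r\le1),\qquad w=c_2r^{4-2n}+c_3r^{2-2n}\ \ (r\ge2).$$

For small $\epsilon$ and large $a$, the function $\psi=\epsilon a^2w(r/a)$ is a Kähler potential on $X$. On $\{r\le a\}$ we have $S(\omega_\psi)=O(r^{-2-\tau})$, because multiples of $\omega_V$ are scalar-flat. On $\{r\ge a\}$,
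$$S(\omega_\psi)=\epsilon a^{-2}g(r/a)+S_0+O\big((\epsilon^2+a^{-\tau})\,a^{-2}(r/a)^{-2n-\tau}\big).$$
So $S(\omega_\psi)\omega_\psi^n=\nu+\nu'$. Here $\nu\ge0$ is supported in $\{r\le2a\}$ and has mass $|\nu|\ge c\epsilon a^{2n-2}$. The error $\nu'$ has total variation at most $C(\epsilon^2+a^{-\tau})a^{2n-2}$. Fix $\epsilon$ and then $a$ so that this variation is at most $\eta|\nu|$.

Apply Proposition 2.1 to $\psi_\rho=\zeta(r/\rho)\psi$ and $\varphi$, and let $\rho\to\infty$. Uniformly in $\rho$ and $\theta\in[0,1]$, we have $\psi_\rho=O(r^{4-2n})$ and $S(\omega_{\theta\psi_\rho})=O(r^{-2n})$. Hence $|\mathcal M(\psi_\rho)|\le C_\eta$.

By (2.3), $\|\xi\|_p$ stays bounded as $\rho\to\infty$. So the region $\{r\ge\rho\}$ contributes $O(\rho^{-2n/p})$ to $\int\xi S(\omega_{\psi_\rho})\omega_{\psi_\rho}^n$. Parts (1) and (2) of Proposition 2.1 now give
$$|\nu|\max_{\{r\le2a\}}(\varphi-\psi)+\eta|\nu|\,\big(\|\varphi\|_\infty+\|\psi\|_\infty\big)\ge-C_\eta .$$
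This proves the lemma with $r_1=2a$. ∎

*Proof of Theorem 3.* Suppose the scales $R=R_j$ of $\varphi=\varphi_j$ tend to infinity, and pass to the subsequence of Theorem 2. By the minimality in (1.2), either $|h_j|=1$ somewhere on $\{r=R\}$ or $\|\varphi_j\|_\infty=R^2$. Proposition 4.3 excludes the first alternative for large $j$. It therefore suffices to prove $\|\varphi_j\|_\infty=o(R^2)$.

Adding a multiple of $\ell$ and a constant to $r^2$, we get a function $\Psi$ with $dd^c\Psi\ge\omega_0$ and $0\le\Psi\le Cr^2$. Then $\Phi=\Psi+\varphi$ is strictly plurisubharmonic. Put
$$m(\rho)=\max_{\{r\le\rho\}}\Phi .$$

Fix $r_2>4r_0$ such that, for $r\geq r_2$, the Levi form of $y(r)=\log r^2-r^{-\tau/2}$ has a negative eigenvalue. For $a\ge0$, the function $\Phi-ay$ then has no local maximum in $\{r>r_2\}$. Hence $m(\rho)$ is a convex function of $y(\rho)$ for $\rho\ge r_2$.

Let $\eta>0$. Choose $\delta<1/10$ with $\delta^2\le\eta$ and $\Psi\le\eta R^2$ on $\{r\le\delta R\}$. By Proposition 4.2, for large $j$,
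$$|\varphi|\le\eta R^2\quad\text{on }\{r\ge\delta^2R/2\}.\tag{5.1}$$
So $m(\delta R)\le2\eta R^2$, and $\varphi\le2\eta R^2$ on all of $X$.

We turn to the lower bound. Lemma 5.1, applied to $\varphi_j'$, gives $m(r_1)\ge-\eta R^2-C_\eta$. Convexity gives $m(r_2)\ge m(r_1)-o(R^2)$. Thus $m(r_2)\ge-2\eta R^2$ for large $j$. Using convexity again,
$$m(2\rho)-m(\rho)\le\frac{C_3\,\eta R^2}{\log(R/\rho)},\qquad r_2\le\rho\le\delta^2R .\tag{5.2}$$
From here on, constants are independent of $\eta$ and $\delta$.

Let $\rho=2^ir_2\le\delta^2R$. Put $A_0=\{r\le r_2\}$ and $A_i=\{\rho/2\le r\le\rho\}$ for $i\ge1$. If $v\le0$ is plurisubharmonic on $\{r<2\rho\}$ and $\max_{\{r=\rho\}}v\ge-1$, then
$$\int_{A_i}e^{-cv}\omega_0^n\le C\rho^{2n}.$$
This is Hörmander's local exponential integrability estimate [Hö, §4.4], applied along chains of coordinate balls. The constants do not depend on $i$, because the rescaled annuli are connected and have uniformly bounded geometry and diameter. By (5.2), the estimate applies to
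$$v=\frac{\log(R/\rho)}{C_3\,\eta R^2}\,\big(\Phi-m(2\rho)\big).$$

Let $B>3$ and $\Omega=\{\varphi<-B\eta R^2\}$. By (5.1), $\Omega\subset\{r<\delta^2R/2\}$. On $\Omega\cap A_i$ we have $v\le-C_3^{-1}(B-3)\log(R/\rho)$. Therefore
$$\operatorname{Vol}(\Omega\cap A_i)\le C\rho^{2n}(\rho/R)^{c(B-3)/C_3}.$$
On the other hand, Lemma 3.1 gives $e^{2nF}\le C(R/\rho)^{8nN}$ on $A_i$. Fix $B$ with $c(B-3)/C_3\ge8nN$. Summing over $i$,
$$\int_\Omega e^{2nF}\omega_0^n\le C(\delta^2R)^{2n}.\tag{5.3}$$

For $\kappa\ge0$, let $f_\kappa=(-\varphi-B\eta R^2-\kappa)_+$. As in Yau's $C^0$ estimate [Yau], integration by parts gives
$$\frac1n\int|\partial f_\kappa|^2\omega_0^n\le\int f_\kappa(\omega^n-\omega_0^n)\le\int f_\kappa\,e^F\omega_0^n .$$
The De Giorgi–Stampacchia iteration, with the Sobolev inequality and (5.3), yields
$$\sup f_0\le C\operatorname{Vol}(\Omega)^{1/(2n)}\,\|e^F\|_{L^{2n}(\Omega)}\le C\delta^4R^2 .$$
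Hence $\|\varphi_j\|_\infty\le C\eta R_j^2$ for large $j$. Since $\eta$ is arbitrary, this is the required contradiction. ∎

Corollary 1 follows from Lemma 2.1 and Theorems 1 and 3.

*Proof of Corollary 2.* Let $\omega_D\in2\pi c_1(N_D)$ have constant scalar curvature $S_D>0$, and put
$$\beta=\frac{S_D}{n(n-1)} .$$
Choose a Hermitian metric on $\mathcal O(D)$ whose curvature restricts to $\omega_D$. On $V=N_D\setminus0$, put $r^2=|\cdot|^{-2\beta}$. Then $\omega_V=\frac12dd^cr^2$ is a Kähler cone metric. Its Ricci form is the pullback of $\operatorname{Ric}(\omega_D)-n\beta\omega_D$, which is trace-free by the choice of $\beta$.

Let $f$ be the norm of a defining section of $D$, raised to the power $-2\beta$. Identify neighbourhoods of $D$ in $N_D$ and in $\bar X$ by a smooth tubular map. In adapted holomorphic coordinates $(z,w)$ with $D=\{w=0\}$, this map changes $(z,\log w)$ by $O(|w|)$, and $f=r^2(1+O(|w|))$. The same estimates hold for all derivatives in $(z,\log w)$. In these coordinates $r^{-2}\omega_V$ is uniformly equivalent to the flat metric, with bounded derivatives, and $|w|$ is comparable to $r^{-1/\beta}$.

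Let $\alpha$ be any closed real $(1,1)$-form on $\bar X$, and let $\Theta\in2\pi c_1(\mathcal O(D))$ be Kähler. Both lie in $C^\infty_{-2}$, and $\Theta$ is exact on $X$. For large $A$, the form
$$\omega_0=\alpha+A\Theta+\tfrac12dd^cf$$
is an AC Kähler form in $[\alpha]|_X$ with cone $V$. Corollary 1 applies. ∎

**Remark 5.1.** For $m\ge1$, consider the smooth ample divisor
$$D=\{x_0^{2m}y_0+x_0^mx_1^my_1+x_1^{2m}y_2=0\}\subset\mathbb P^1\times\mathbb P^2 .$$
It is isomorphic to $\mathbb P^1\times\mathbb P^1$, so each of its Kähler classes contains a metric of constant positive scalar curvature. Its complement therefore has complete scalar-flat Kähler metrics. It has no Ricci-flat Kähler metric, since the bidegree $(2m,1)$ is not proportional to $(2,3)$.

**Remark 5.2.** The assumption $n\ge3$ is used in Lemmas 2.3, 3.3 and 5.1. For $n=2$, every scalar-flat Kähler cone is flat, and the question belongs to the ALE theory of [LV, HV]. We do not treat that case, nor uniqueness.
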